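\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\str}{\operatorname{str}}
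\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Irreducibility of quantum reduction]{On the irreducibility of quantum reduction for $W$-superalgebras of type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an arbitrary even nilpotent element of $\gl_{M|N}$. We prove that, at every level and for every good grading, quantum Hamiltonian reduction sends each irreducible module in the Kazhdan--Lusztig category to an irreducible module or to zero. More precisely, every submodule of a reduction is the reduction of a submodule. The same method identifies a localization of $U(\gl_{M|N})$ with the tensor product of a truncated shifted super Yangian and a ring of differential operators. An example for $\mathfrak{sp}_4$ shows that irreducibility can fail outside type A.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

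A $W$-superalgebra is obtained by quantum Hamiltonian reduction from a Lie superalgebra $\g$ and an even nilpotent element $f$. The affine version $\W^\kappa(\g,f)$ is a vertex superalgebra depending on a level $\kappa$ \cite{KRW,KW}, and the finite version is its Zhu algebra \cite{DK}. For $\g=\gl_{M|N}$, Peng identified the finite $W$-superalgebra with a truncated shifted super Yangian, first for a class of nilpotent elements \cite{Pe1} and later for all of them \cite{Pe2}, extending a theorem of Brundan and Kleshchev \cite{BK}. A main purpose of such descriptions is to understand irreducible representations; see \cite{LP} for recent progress.

In the affine case, representations are produced from modules over $\widehat\g$ by the reduction functor $H_f$. The basic question is whether this functor preserves irreducibility. Frenkel, Kac and Wakimoto \cite{FKW}, and then Kac, Roan and Wakimoto \cite{KRW}, conjectured that the reduction of an irreducible admissible module is irreducible or zero.

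The question makes sense at every level. Arakawa answered it for minimal $f$, including the case of Lie superalgebras \cite{A1}. For Lie algebras he proved that $H_f$ is exact on the Kazhdan--Lusztig category \cite{A4}. He also treated a twisted variant, the ``$-$'' reduction, for principal $f$ and in type A \cite{A2,A3}; this gives information on $H_f$ itself under regularity conditions. Further results are available at admissible levels \cite{AE} and at irrational levels \cite{CDN}. At other levels the statement is often taken as a hypothesis, as in \cite{SYZ}. We know of no general result in the literature for Lie superalgebras and non-minimal $f$.

In this article we answer the question on the Kazhdan--Lusztig category of $\gl_{M|N}$, with no restriction on $f$, the good grading or the level. Our main result (Theorem \ref{main}) says that, for an integrable module $X$,
\begin{center}
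{\em every submodule of $H_f(X)$ is the reduction of a submodule of $X$.}
\end{center}
Hence $H_f$ sends every irreducible module to an irreducible module or to zero. Moreover, it embeds the quotient of the Kazhdan--Lusztig category by its kernel as a full subcategory of $\W^\kappa(\g,f)$-modules that is closed under subquotients (Corollary \ref{KLcor}). The theorem applies to any vertex superalgebra with integrable $\gl_{M|N}$-currents and to its integrable modules.

The proof removes the columns of a pyramid one at a time, starting from the shortest, as in \cite{BK,Pe1}. For example, a nilpotent element of $\gl_{2|3}$ with one even and one odd Jordan block has the pyramid
\[
\begin{array}{|c|c|c|}
\cline{1-2} + & + & \multicolumn{1}{c}{}\\
\hline - & - & -\\
\hline \multicolumn{1}{c}{V_3}&\multicolumn{1}{c}{V_2}&\multicolumn{1}{c}{V_1}
\end{array}
\]
in which $f$ moves each box one step to the left. The constraints attached to the column $V_1$ form an abelian subalgebra. Since $f$ is injective on $V_1$, their prescribed value lies in an {\em open} orbit of a subgroup that acts freely on it. After one determinant is inverted, a module therefore splits into its reduction and a factor of chiral differential operators on this subgroup. Submodules can then be lifted and intersected with the original module.

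The use of such subgroups goes back to Gelfand and Kirillov \cite{GK}. Inverting a current to recover a vertex algebra from its reduction is the idea of inverse Hamiltonian reduction, developed in \cite{Ad,Fe} and, for $\gl_N$ at generic level, in \cite{BN}; see also \cite{FN} for reduction in stages at generic level. The argument below is carried out directly on modules and needs no genericity.

The finite form of the argument realizes each truncated shifted super Yangian as a tensor factor of a localization of $U(\gl_{M|N})$ (Theorem \ref{finite}). The restriction to type A cannot simply be dropped: for $\mathfrak{sp}_4$ we find an irreducible module with decomposable reduction (Proposition \ref{example}). We prove no positive result for other types.

In \S2 we recall the reduction functor and introduce integrable modules. In \S3 we show that the good grading is immaterial. Localization of vertex superalgebras is treated in \S4, and one column is removed in \S5. The main theorem is proved in \S6. The finite case is the subject of \S7, and the example is given in \S8.

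{\em Notation:} The ground field is $\C$. Vertex algebras and their modules are $\Z_2$-graded, and brackets and symmetric algebras are understood in the super sense. We write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$, and $\partial$ is the translation operator. A sign written as $\pm$ depends only on parities and plays no role.

\section{$W$-superalgebras and pyramids}

Let $V=\C^{M|N}$ and $\g=\gl(V)$. Let $f\in\g$ be even and nilpotent, and put $\chi(a)=\str(fa)$. A {\em level} is a form
\[
\kappa(a,b)=k\str(ab)+k'\str(a)\str(b),\qquad k,k'\in\C.
\]
For a subalgebra $\fq\subseteq\g$, let $\V^\kappa(\fq)$ be its universal affine vertex superalgebra. On its modules we write $a_{(n)}=at^n$ for $a\in\fq$.

\subsection{The reduction functor}
Fix a homogeneous Jordan basis for $f$. Let $\fm\subseteq\g$ be a subalgebra that is strictly triangular for some ordering of this basis and satisfies $\chi([\fm,\fm])=0$. Let $F(\fm)$ be the vertex superalgebra of ghosts $b_u,c^u$, where $u$ runs over a basis of $\fm$. They have the parity opposite to that of $u$, and cohomological degrees $-1$ and $1$. For a module $X$ over the currents of $\fm$, the complex $C(\fm,X)=X\otimes F(\fm)$ has as differential $d$ the zero mode of
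\begin{equation}\label{Q}
\sum_u\pm\big(u-\chi(u)\big)c^u-\tfrac12\sum_{u,v}\pm\, b_{[u,v]}c^uc^v.
\end{equation}
The signs are those of \cite[\S1]{KW}, with $f$ replaced by $-f$. If $s$ normalizes $\fm$, we set $\hat s=s+\sum_v\pm b_{[s,v]}c^v$. This current gives the diagonal action of $s$ on $X\otimes F(\fm)$.

A real diagonal matrix $x$ is {\em good} if $[x,f]=-f$ and $\ad x$ has no positive eigenvalue on the centralizer $\g^f$. Let $\g_j$ be the eigenspaces of $\ad x$ and put $\fn=\g_{\geq1/2}$. The form $\chi([u,v])$ is non-degenerate on $\g_{1/2}$, and it defines a vertex superalgebra $\Phi$ of neutral free fields $\Phi_u$, $u\in\g_{1/2}$. Put
\[
C_x(X)=X\otimes F(\fn)\otimes\Phi,
\]
with differential the zero mode of the sum of \eqref{Q} for $\fn$ and $\sum_u\pm\Phi_uc^u$. We denote its cohomology by $H^i_f(X)$ and set $H_f=H^0_f$.

The good gradings of \cite{KRW,KW} are those with all $j\in\frac12\Z$. Each of them is diagonal in a suitable Jordan basis, and for them $C_x$ is the usual complex. The affine $W$-superalgebra is
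\[
\W^\kappa(\g,f)=H_f(\V^\kappa(\g)).
\]

If $\A$ is a vertex superalgebra with the required currents and $X$ is an $\A$-module, then each of these complexes for $\A$ is a dg vertex superalgebra, and the one for $X$ is a dg module over it. We call a map of complexes {\em multiplicative} if it respects these structures.

\subsection{Pyramids}
Let $\ell$ be the size of the largest Jordan block. Draw the blocks as the rows of a left-justified diagram $\pi$, so that $f$ moves each box to the left. Number the columns from right to left, and let $V_i$ be the span of the $i$-th column. Then
\[
V=V_1\oplus\cdots\oplus V_\ell,\qquad f:V_i\hookrightarrow V_{i+1}\quad(i<\ell),\qquad fV_\ell=0.
\]
Let $x_0$ act on $V_i$ by $-i$. It is good, because $\g^f$ preserves the kernels $V_i\oplus\cdots\oplus V_\ell$ of the powers of $f$. For $x_0$ we have $\g_{1/2}=0$ and $C_{x_0}(X)=C(\fn(V),X)$, where
\[
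\fn(V)=\bigoplus_{i<j}\Hom(V_j,V_i)\ \subseteq\ \fq(V):=\{a\in\g\mid aV_1=0\}.
\]

\subsection{Integrable modules}
Let $\fq$ be $\g$ or $\fq(V)$, and let $\lambda=(\lambda_{\bar0},\lambda_{\bar1})\in\C^2$.

\begin{definition}
A $\V^\kappa(\fq)$-module is {\em $\lambda$-integrable} if
\begin{enumerate}
\item $\fq[t]$ acts locally finitely and $t\fq[t]$ acts locally nilpotently;
\item each diagonal matrix unit $e_{ii}\in\fq$ acts semisimply, with eigenvalues in $\lambda_{|i|}+\Z$, where $|i|$ is the parity of the $i$-th basis vector.
\end{enumerate}
A {\em $\fq$-algebra} is a vertex superalgebra $\A$, equipped with a homomorphism $\V^\kappa(\fq)\to\A$ for some level $\kappa$, that is $0$-integrable as a module.
\end{definition}

For example, $\V^\kappa(\fq)$ is a $\fq$-algebra. The {\em Kazhdan--Lusztig category} $\KL^\lambda_\kappa$ is the category of $\lambda$-integrable $\V^\kappa(\g)$-modules. It is closed under subquotients. Every irreducible highest weight $\widehat\g$-module of level $\kappa$ with finite-dimensional top lies in $\KL_\kappa^\lambda$ for some $\lambda$. The parameter $\lambda$ is needed because finite-dimensional $\g$-modules come in continuous families.

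\section{Change of the good grading}

In this section $\A$ is a $\g$-algebra and $X$ is a $\lambda$-integrable $\A$-module. We follow the method of adjacent gradings of \cite{BG}, which was applied to affine $W$-algebras in \cite{AKM}.

\begin{lemma}\label{lagr}
Let $x$ be good, and let $\g_{1/2}=\fl\oplus\fl'$ be a decomposition into isotropic subspaces. Put $\fm=\g_{>1/2}\oplus\fl$. Then $C_x(X)$ and $C(\fm,X)$ are linked by natural multiplicative quasi-isomorphisms.
\end{lemma}

\begin{proof}
Let $R$ be the polynomial superalgebra in the creation modes of $\Phi_u$ $(u\in\fl)$ and $c^u$ $(u\in\fl')$. Put
\[
G(X)=X\otimes F(\fm)\otimes R\subseteq C_x(X).
\]
Since $[\fn,\fn]\subseteq\fm$ and $\fl$ is isotropic, $G(\A)$ is a $d$-stable vertex subalgebra in which $R$ is central, and $G(X)$ is a dg module over it. Dividing by the augmentation ideal $R_+$ gives the second of the two multiplicative maps
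\[
C_x(X)\longleftarrow G(X)\longrightarrow C(\fm,X).
\]

We have $C_x(X)=R'\otimes G(X)$, where $R'$ is the polynomial superalgebra in the creation modes of $b_u$ and $\Phi_u$ for $u\in\fl'$. Modulo $G(\A)$, these fields satisfy $db_u=\pm\Phi_u$ and $d\Phi_u=0$. Filter increasingly by the degree in $R'$. The associated graded complex is the tensor product of $G(X)$ with a Koszul complex whose cohomology is $\C$. So the first map is a quasi-isomorphism.

On $G(X)$ we have $d=d_\fm+\delta+r$. Here $d_\fm$ is the differential of $C(\fm,X)$, and $\delta$ is the de Rham differential of $R$, which takes the $\Phi_u$ to the $c^v$. The operator $r$ is a sum of terms $\rho\otimes m$, where $m$ is multiplication by an element of $R_+$ and $\rho$ is a mode with non-negative index of one of the fields
\[
\hat u\quad(u\in\fl'),\qquad b_u\quad(u\in\g_1),\qquad c^u\quad(u\in\fl).
\]

Grade $F(\fm)$ by conformal weight, with $b_u$ of weight $1$ and $c^u$ of weight $0$. Modes $\rho$ of the first two kinds raise the $x$-eigenvalue by at least $\frac12$ and do not raise the ghost weight. Modes of the third kind lower the ghost weight by at least $1$ and the $x$-eigenvalue by $\frac12$. Each vector of $C(\fm,X)$ lies in a space $X_0\otimes F(\fm)_{\leq n}$, with $X_0$ finite-dimensional and $\g[t]$-stable. This space is stable under all the $\rho$, and the real parts of the $x$-eigenvalues on it are bounded above. Hence each vector is killed by all sufficiently long products of the $\rho$.

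Choose $h$ on $R_+$ with $\delta h+h\delta=1$. On the kernel $C(\fm,X)\otimes R_+$ of the second map,
\[
dh+hd=1+(rh+hr).
\]
The last term is locally nilpotent. Thus $dh+hd$ is invertible and the kernel is acyclic.
\end{proof}

\begin{proposition}\label{indep}
The vertex superalgebra $H_f^\bullet(\A)$ and its module $H_f^\bullet(X)$ do not depend on the good element $x$, up to isomorphisms natural in $X$.
\end{proposition}

\begin{proof}
Put $x_s=(1-s)x_0+sx$ for $0\leq s\leq1$. Each $x_s$ is good, since $\g^f$ has a basis of common eigenvectors for $x_0$ and $x$. The eigenvalues of $\ad x_0$ are integers, so $\frac12$ is an eigenvalue of $\ad x_s$ for only finitely many $s$. Between these values the complex $C_{x_s}(X)$ does not change.

At such a value, $\g_{1/2}=\fl^+\oplus\fl^-$, where $\ad(x-x_0)$ has positive eigenvalues on $\fl^+$ and negative ones on $\fl^-$. Both subspaces are isotropic, because $x-x_0$ commutes with $f$. The complexes on the two sides of $s$ are $C(\g_{>1/2}\oplus\fl^\pm,X)$. Now apply Lemma \ref{lagr}.
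\end{proof}

\section{Localization}

Let $\A$ be a vertex superalgebra, and let $y\in\A$ be an even element whose modes commute with each other. Put $T=y_{(-1)}$ and
\[
y_+(z)=\sum_{n<0}y_{(n)}z^{-n-1},\qquad y_-(z)=\sum_{n\geq0}y_{(n)}z^{-n-1}.
\]
Call an $\A$-module $X$ {\em $y$-nilpotent} if each vector is killed by all sufficiently long products of the $y_{(n)}$, $n\geq0$. Set $X_y=\C[T^{\pm1}]\otimes_{\C[T]}X$. On this space $y_+(z)$ is an invertible power series.

\begin{lemma}\label{loc}
Suppose that $\A$ and $X$ are $y$-nilpotent. Then $\A_y$ is a vertex superalgebra and $X_y$ is an $\A_y$-module, compatibly with the maps $\A\to\A_y$ and $X\to X_y$. For $a\in\A_y$ we have
\begin{equation}\label{inverse}
Y(T^{-1}a,z)=\sum_{i\geq0}(-1)^iy_+(z)^{-1-i}\,Y(a,z)\,y_-(z)^i.
\end{equation}
\end{lemma}

\begin{proof}
Let $a\in\A$ and $v\in X$. We have
\begin{align*}
Y(Ta,z)&=y_+(z)Y(a,z)+Y(a,z)y_-(z),\\
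[T,Y(a,z)]&=\sum_{n\geq0}(-1)^nz^{-n-1}Y(y_{(n)}a,z).
\end{align*}
The second formula shows that a power of $\ad T$ kills $Y(a,z)$. For $p,q\geq0$ it follows that $Y(T^pa,z)T^qv$ equals
\begin{equation}\label{poly}
\sum_{i,j}\binom pi\binom qj\,y_+(z)^{p-i}\,T^{q-j}\big((-\ad T)^jY(a,z)\big)y_-(z)^iv,
\end{equation}
where $i$ and $j$ run over finite ranges independent of $p$ and $q$.

In $X_y((z))$, the expression \eqref{poly} makes sense for all $p,q\in\Z$.The order of its pole is bounded independently of $p$ and $q$. Each of its coefficients is $T^{p+q}$ times a polynomial in $p,q$ with coefficients in $X_y$. We take it as the definition of $Y(T^pa,z)T^qv$, both for $X$ and for $\A$ itself.

Independence of the chosen representatives, the vacuum axioms, the Borcherds identity and \eqref{inverse} now all have the same form. After removing a power of $T$, each is a polynomial identity in the exponents of the arguments. Each holds when the exponents are large, since the arguments then come from $\A$ and $X$. So each holds for all integers.
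\end{proof}

\section{Removing a column}

In this section $\ell\geq2$, $\A$ is a $\fq(V)$-algebra, and $X$ is a $\lambda$-integrable $\A$-module. Put $Z=V_2\oplus\cdots\oplus V_\ell$, and write $Z=fV_1\oplus Z'$, where $Z'$ is spanned by the remaining boxes. Define subalgebras of $\fq(V)$ by
\[
\fa=\Hom(Z,V_1),\qquad \fb=\Hom(fV_1,Z).
\]
Then $\fa$ is abelian, $[\fb,\fa]\subseteq\fa$, and $\kappa(\fa,\fq(V))=0$. The Lie superalgebra $\fb$ belongs to the supergroup
\[
B=\{g\in GL(Z)\mid g|_{Z'}=\mathrm{id}\}.
\]

The supertrace identifies $\fa^*$ with $\Hom(V_1,Z)$, and $\chi|_\fa$ with $f|_{V_1}$. The map $g\mapsto g\circ f|_{V_1}$ identifies $B$ with the open subscheme $\Omega\subseteq\fa^*$ of maps whose component in $fV_1$ is invertible. Identify $fV_1$ with $V_1$. Let $y_0,y_1\in S(\fa)$ be the determinants of the even--even and odd--odd blocks of that component. Then
\[
\Omega=\{y\neq0\},\qquad y:=y_0y_1,\qquad y(\chi)=1.
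\]
Both $y_0$ and $y_1$ are semi-invariants of $\fb_{\bar0}$.

We regard $y$ as an element of $\A$, through the commuting currents of $\fa$. The algebra $\fa[t]$ acts locally nilpotently on $\A$ and $X$: it acts locally finitely, and it shifts the eigenvalues of $\mathrm{id}_Z\in\fq(V)$ by $-1$. For $n\geq0$, every term of $y_{(n)}$ has a factor in $\fa[t]$. Hence $\A$ and $X$ are $y$-nilpotent, and Lemma \ref{loc} applies.

Put $\fa_-=t^{-1}\fa[t^{-1}]$ and $\fb_-=t^{-1}\fb[t^{-1}]$, and let
\[
E=(X_y)^{\fa[t]}=X^{\fa[t]}[T^{-1}].
\]
On $E$, the operator $T$ is the polynomial $y$ evaluated on $\fa t^{-1}$. So $E$ is a module over $\OO=S(\fa_-)[y^{-1}]$, the ring of functions on the arc space of $\Omega$. The algebra $\fb[t]$ acts compatibly on $E$ and $\OO$. For $b\in\fb$, define
\[
\omega(b)=-\lambda_{\bar0}\frac{[b,y_0]}{y_0}-\lambda_{\bar1}\frac{[b,y_1]}{y_1}\in\OO,
\]
and set
\[
X^\flat=\{v\in E\mid t\fb[t]v=0,\ bv=\omega(b)v\text{ for all }b\in\fb\}.
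\]
For $X=\A$ we take $\lambda=0$. Then $\A^\flat$ is the commutant of the currents of $\fa\oplus\fb$ in $\A_y$. It is a vertex subalgebra, and its modes preserve $X^\flat$.

\begin{lemma}\label{split}
Multiplication gives bijections
\[
U(\fb_-)\otimes E\longrightarrow X_y,\qquad \OO\otimes X^\flat\longrightarrow E.
\]
Moreover, $H^i(\fa[t],X_y)=0$ for $i>0$.
\end{lemma}

\begin{proof}
The first part is a form of Kashiwara's lemma. Let $P_p\subseteq X_y$ be the subspace killed by all products of $p+1$ elements of $\fa[t]$. Then $P_0=E$ and $\bigcup_pP_p=X_y$. Let $S^p_E$ be the space of supersymmetric $p$-linear maps from $\fa[t]$ to $E$ that factor through $\fa[t]/t^n\fa[t]$ for some $n$. Applying $p$ elements of $\fa[t]$ to a vector gives an embedding
\[
P_p/P_{p-1}\hookrightarrow S^p_E.
\]

An element $b\in\fb_-$ maps $P_p$ to $P_{p+1}$. Under these embeddings it acts as multiplication by the $\OO$-valued linear form $a\mapsto[a,b]$ on $\fa[t]$. For $a\in\fa$ and $b\in\fb$, the operator $[at^m,bt^{-n}]$ on $E$ is zero if $m\geq n$, and it is the function $[a,b]$ on $\Omega$ if $m=n-1$. Since $B$ acts simply transitively on $\Omega$, the matrix of the functions $[a,b]$, taken in bases of $\fa$ and $\fb$, is invertible over $\OO$. By triangularity, a basis of $\fb_-$ gives an $\OO$-basis of the linear forms. Therefore the composition
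\begin{equation}\label{symbols}
S^p(\fb_-)\otimes E\longrightarrow P_p/P_{p-1}\hookrightarrow S^p_E
\end{equation}
is bijective, and so both maps are. This gives the first bijection.

Filter the cochain complex of $\fa[t]$ by the sum of $p$ and the cochain degree. By \eqref{symbols}, the associated graded complex is a polynomial de Rham complex with coefficients in $E$. This gives the vanishing.

For the second bijection, let $bt^n$ act on $E$ by $bt^n-\delta_{n,0}\omega(b)$. This is the action of $\fb[t]$ on the formal product $E\cdot y_0^{\lambda_{\bar0}}y_1^{\lambda_{\bar1}}$, so it is a representation compatible with the $\OO$-module structure. The function $\omega(b)$ is constant for $b\in\fb_{\bar0}$, and $\omega(e_{ii})=\lambda_{|i|}$ for $e_{ii}\in\fb$. Since $X$ is $\lambda$-integrable and $y$ is a semi-invariant, the new action of $\fb_{\bar0}[t]$ is locally finite, it has integral weights, and $t\fb_{\bar0}[t]$ acts locally nilpotently. Hence the new action integrates to the supergroup $B[[t]]$.

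Now $\OO$ is the coordinate ring of $B[[t]]$, and $E$ is an equivariant $\OO$-module whose invariants are $X^\flat$. The fundamental theorem of Hopf modules gives $E=\OO\otimes X^\flat$.
\end{proof}

Write $\Psi(X)=H^0(C(\fa,X))$.

\begin{lemma}\label{coh}
The multiplicative maps
\[
C(\fa,X)\longrightarrow C(\fa,X_y)\longleftarrow X^\flat
\]
are quasi-isomorphisms. Thus $C(\fa,X)$ has cohomology only in degree $0$, the functor $\Psi$ is exact, and $\Psi(X)\cong X^\flat$ as a module over $\Psi(\A)\cong\A^\flat$.
\end{lemma}

\begin{proof}
The polynomial $y-1$ lies in the ideal generated by the elements $a-\chi(a)=\pm db_a$, $a\in\fa$. So $y-1$ is a coboundary, and $T$ acts as the identity on the cohomology of $C(\fa,X)$. Localization is exact, so the first map is a quasi-isomorphism.

As $\fa$ is abelian, the differential is the sum of the cochain differential of $\fa[t]$ and the Koszul differential of the elements
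\begin{equation}\label{coords}
at^{-n}-\delta_{n,1}\chi(a),\qquad a\in\fa,\quad n\geq1.
\end{equation}
Filter increasingly by the number of $b$-ghosts. By Lemma \ref{split}, $C(\fa,X_y)$ is quasi-isomorphic to its subcomplex given by the Koszul complex of $E=\OO\otimes X^\flat$. The elements \eqref{coords} are coordinates centered at a point of $\operatorname{Spec}\OO$. So this Koszul complex has cohomology $X^\flat$, in degree $0$.
\end{proof}

\begin{proposition}\label{step}
Every $\Psi(\A)$-submodule of $\Psi(X)$ is equal to $\Psi(X')$ for some $\A$-submodule $X'\subseteq X$.
\end{proposition}

\begin{proof}
By Lemma \ref{coh}, we are given an $\A^\flat$-submodule $S\subseteq X^\flat$. Put
\[
P=U(\fb_-)\cdot\OO S\subseteq X_y.
\]
The space $\OO S$ is killed by $\fa[t]$, and it is stable under $\fa_-$ and $\fb[t]$. By the PBW theorem, $P$ is stable under all modes of $\fa\oplus\fb$, and hence under all modes of $y$. On the graded pieces $S^p(\fb_-)\otimes\OO S$ of $P$, the operator $T$ is multiplication by $y$. So $T$ is bijective on $P$. Finally, $P$ is stable under the modes of $\A^\flat$, since these preserve $S$ and commute with $\fb_-$ and $\OO$.

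Consider the elements of $\A_y$ all of whose modes preserve $P$. They form a vertex subalgebra that contains $\fa$, $\fb$ and $\A^\flat$. By \eqref{inverse}, it is stable under $T^{-1}$. By Lemma \ref{split} for $\A$, it is therefore all of $\A_y$. So $P$ is an $\A_y$-submodule.

Let $X'$ be the preimage of $P$ in $X$. Every vector of $X_y$ is moved into the image of $X$ by a power of $T$, and $TP=P$. Hence $X'_y=P$. Lemma \ref{split} gives $P\cap X^\flat=S$, that is, $(X')^\flat=S$.
\end{proof}

\section{Main theorem}

\begin{theorem}\label{main}
Let $f\in\gl_{M|N}$ be even and nilpotent, and fix any good grading for $f$. Let $\A$ be a $\gl_{M|N}$-algebra of any level, and let $X$ be a $\lambda$-integrable $\A$-module. Then:
\begin{enumerate}
\item $H^i_f(X)=0$ for $i\neq0$, so that $H_f$ is exact on such modules;
\item every $H_f(\A)$-submodule of $H_f(X)$ is equal to $H_f(X')$ for some $\A$-submodule $X'\subseteq X$.
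\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{indep} we may take $x=x_0$. We prove both statements for the complex $C(\fn(V),X)$, assuming only that $\A$ is a $\fq(V)$-algebra and that $X$ is $\lambda$-integrable over $\fq(V)$. We use induction on $\ell$, for all levels at once. If $\ell=1$, then $\fn(V)=0$ and there is nothing to prove.

Let $\ell\geq2$, and keep the notation of \S5. The pyramid of $f|_Z$ is $\pi$ with its shortest column removed, and $\fn(V)=\fn(Z)\ltimes\fa$. Put $K=C(\fa,X)$.

An element $s\in\fq(Z)$ kills $V_2\supseteq fV_1$, so $\chi([s,\fa])=0$. Since also $\kappa(s,\fa)=0$, the current $\hat s$ on $K$ commutes with the differential. The ghosts add a multiple of the supertrace form to the level of these currents, which is therefore again a level $\kappa'$ in the sense of \S2. The ghost space $F(\fa)$ is $0$-integrable. Thus $K$ is a complex of $\lambda$-integrable $\V^{\kappa'}(\fq(Z))$-modules. In particular, $\Psi(\A)$ is a $\fq(Z)$-algebra and $\Psi(X)$ is a $\lambda$-integrable module over it. Collecting the terms of \eqref{Q}, we find
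\begin{equation}\label{total}
C(\fn(V),X)=C(\fn(Z),K),
\end{equation}
where the right side is the total complex.

Let $\Theta$ denote the functor $H^0(C(\fn(Z),-))$. Apply the induction hypothesis to the algebra $\V^{\kappa'}(\fq(Z))$. It says that, on $\lambda$-integrable modules, $C(\fn(Z),-)$ has cohomology only in degree $0$ and $\Theta$ is exact. Hence, for a bounded complex $L$ of such modules, there is a natural isomorphism
\[
H^i\big(C(\fn(Z),L)\big)\cong\Theta(H^i(L)).
\]
Every complex is a filtered union of bounded subcomplexes, so this holds for all $L$. In particular, $C(\fn(Z),-)$ preserves quasi-isomorphisms.

By Lemma \ref{coh}, the maps
\[
K\longleftarrow\tau_{\leq0}K\longrightarrow\Psi(X)
\]
are quasi-isomorphisms. They are multiplicative and respect the currents $\hat s$. Together with \eqref{total}, this proves (1) and gives compatible isomorphisms
\[
H_f(\A)\cong\Theta(\Psi(\A)),\qquad H_f(X)\cong\Theta(\Psi(X)),
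\]
natural in $X$.

Let $S$ be a submodule of $H_f(X)$. By the induction hypothesis for the algebra $\Psi(\A)$, we have $S=\Theta(S')$ for a $\Psi(\A)$-submodule $S'\subseteq\Psi(X)$. By Proposition \ref{step}, $S'=\Psi(X')$ for an $\A$-submodule $X'\subseteq X$. Hence $S=H_f(X')$.
\end{proof}

\begin{corollary}\label{KLcor}
Let $\g=\gl_{M|N}$, and let $f$, the good grading, $\kappa$ and $\lambda$ be arbitrary.
\begin{enumerate}
\item If $L\in\KL^\lambda_\kappa$ is irreducible, then $H_f(L)$ is zero or an irreducible $\W^\kappa(\g,f)$-module.
\item The functor induced by $H_f$ on the Serre quotient $\KL^\lambda_\kappa/\ker H_f$ is fully faithful, and its image is closed under subquotients.
\item Non-isomorphic irreducible objects of $\KL^\lambda_\kappa$ with nonzero reductions have non-isomorphic reductions.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\A=\V^\kappa(\g)$. Theorem \ref{main} gives (1) and the closure under subquotients. The induced functor is faithful because $H_f$ is exact.

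Let $\phi:H_f(X_1)\to H_f(X_2)$ be a homomorphism. Its graph is $H_f(\Gamma)$ for a submodule $\Gamma\subseteq X_1\oplus X_2$. The kernel and cokernel of the projection $\Gamma\to X_1$ are killed by $H_f$. So this projection is invertible in the quotient category, where $\Gamma$ defines a morphism $X_1\to X_2$ inducing $\phi$. This proves (2).

Suppose that $X_1$ and $X_2$ are irreducible and that $\phi$ is an isomorphism of nonzero modules. Then $\Gamma$ is a proper submodule of $X_1\oplus X_2$ that maps onto both summands. Hence $X_1\cong X_2$.
\end{proof}

\begin{corollary}
If a $\gl_{M|N}$-algebra $\A$ is simple, then $H_f(\A)$ is zero or simple.
\end{corollary}

\begin{proof}
Let $I$ be an ideal of $H_f(\A)$. Since $H_f$ is exact and commutes with unions, Theorem \ref{main} gives a largest submodule $J\subseteq\A$ with $H_f(J)=I$. The map $\partial:J\to\A/J$ is a homomorphism of $\A$-modules. It induces zero on reductions, because $\partial I\subseteq I$. Hence $H_f(J+\partial J)=I$, and $\partial J\subseteq J$ by maximality. So $J$ is an ideal, and $J=0$ or $J=\A$.
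\end{proof}

\begin{remark}
The results include $\mathfrak{sl}_{M|N}$ for $M\neq N$. Take $k'=-k/(M-N)$, and let the current of the identity matrix act by zero.
\end{remark}

\section{Finite $W$-superalgebras and shifted super Yangians}

Let $A$ be an associative superalgebra with a homomorphism $U(\fm)\to A$. Put $\fm_\chi=\{u-\chi(u)\mid u\in\fm\}$ and
\[
R_\fm(A)=(A/A\fm_\chi)^{\ad\fm}.
\]
Then $\W_\pi=R_{\fn(V)}(U(\g))$ is the finite $W$-superalgebra of the pyramid $\pi$. By the main theorem of \cite{Pe2}, it is isomorphic to the truncated shifted super Yangian $Y_\pi$ attached to $\pi$.

Let $B_\pi$ be the product of the $\ell-1$ supergroups $B$ that occur as the columns are removed. It is open in an affine superspace of dimension $(p|q)=\dim\fn(V)$. We write $\D$ for the ring of differential operators.

\begin{theorem}\label{finite}
There is a superalgebra $\widetilde U$, obtained from $U(\gl_{M|N})$ by $\ell-1$ successive Ore localizations, such that
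\[
\widetilde U\cong\D(B_\pi)\otimes Y_\pi.
\]
\end{theorem}

\begin{proof}
Let $A$ be a superalgebra with a homomorphism $U(\fq(V))\to A$. Assume that the adjoint action is locally finite and that the diagonal matrix units act semisimply with integral eigenvalues. We show by induction on $\ell$ that $\ell-1$ Ore localizations turn $A$ into $\D(B_\pi)\otimes R_{\fn(V)}(A)$.

Since $\ad\fa$ is locally nilpotent and $\fa$ is abelian, $\ad y$ is locally nilpotent. So the powers of $y$ form an Ore set. Let $E$ and $A^\flat$ be the centralizers of $\fa$ and of $\fa\oplus\fb$ in $A_y$. We repeat the proof of Lemma \ref{split}, with $\fa[t]$ replaced by $\ad\fa$ and with $\fb_-$ replaced by left multiplication by $\fb$. It gives $A_y=U(\fb)\otimes E$. Applying the theorem on Hopf modules to the adjoint action of $B$ gives $E=\OO(\Omega)\otimes A^\flat$. Hence
\[
A_y\cong\D(B)\otimes A^\flat.
\]

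The element $y-1$ acts locally nilpotently on $A/A\fa_\chi$. Therefore
\[
A/A\fa_\chi=A_y/A_y\fa_\chi=\Delta\otimes A^\flat,
\]
where $\Delta$ is the $\D(\Omega)$-module of distributions supported at $\chi$. The subspace of $\Delta$ killed by $\fa_\chi$ is one-dimensional, so $R_\fa(A)=A^\flat$.

The algebra $\fq(Z)$ normalizes $\fa_\chi$. Thus it maps to $R_\fa(A)$, and its adjoint action again satisfies our assumptions. We have
\[
A/A\fn(V)_\chi=\Delta\otimes\big(A^\flat/A^\flat\fn(Z)_\chi\big).
\]
Taking invariants first for $\fa$ and then for $\fn(Z)$ gives $R_{\fn(V)}(A)=R_{\fn(Z)}(A^\flat)$. Now apply the induction hypothesis to $A^\flat$.
\end{proof}

The following consequence should be compared with the results of Premet on Goldie fields for $\gl_N$ \cite{Pr}.

\begin{corollary}
The prime ideals of $Y_\pi$ are in bijection with the prime ideals $J$ of $U(\gl_{M|N})$ such that $J\widetilde U\neq\widetilde U$. Suppose that $J$ corresponds to the annihilator of an irreducible $Y_\pi$-module of finite dimension $n$. Then the Goldie quotient ring of $U(\gl_{M|N})/J$ is the algebra of matrices of size $2^qn$ over the skew field of fractions of the $p$-th Weyl algebra.
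\end{corollary}

\begin{proof}
As an algebra, $\widetilde U$ is the ring of matrices of size $2^q$ over $\D_0\otimes Y_\pi$, where $\D_0$ is an Ore localization of the $p$-th Weyl algebra. The ring $\D_0$ is simple with center $\C$. So the prime ideals of $\widetilde U$ correspond to those of $Y_\pi$. The prime ideals of an Ore localization of a Noetherian ring correspond to the prime ideals that survive in it, and the Goldie quotient rings agree.
\end{proof}

\section{An example in type C}

Let $\g=\mathfrak{sp}_4$, and let $f$ have Jordan type $(2,2)$, with its Dynkin grading given by $x$. Then $\fn=\g_1$ is abelian of dimension $3$. We use three known facts for this $\g$.
\begin{enumerate}
\item[(a)] $H_f$ is exact on the Kazhdan--Lusztig category \cite{A4}.
\item[(b)] The $W$-algebra is strongly generated by fields indexed by a basis of $\g^f$ \cite[Theorem 4.1]{KW}.
\item[(c)] At level $k\neq-3$, the conformal weights in the reduction of the Weyl module of highest weight $\mu$ lie in $h_\mu-\mu(x)+\Z_{\geq0}$. Here $\mu$ and $x$ are dominant, and $h_\mu=(\mu|\mu+2\rho)/2(k+3)$. This follows from the decomposition $C=C^+\otimes C^-$ of \cite[\S4]{KW}, applied to the Weyl module.
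\end{enumerate}

\begin{proposition}\label{example}
At level $k=-1$ there is an irreducible module $L$ in the Kazhdan--Lusztig category of $\mathfrak{sp}_4$ such that $H_f(L)$ is a direct sum of two nonzero submodules.
\end{proposition}

\begin{proof}
Let $\A$ be the $\beta\gamma$-system with fields $\beta_{i\epsilon},\gamma_{i\epsilon}$, where $i\in\{1,2\}$ and $\epsilon=\pm$. It carries currents of $\mathfrak{sp}_4$ at level $-1$ (cf.\ \cite{AP}), and $\fn$ is spanned by
\[
e_{ij}=\gamma_{i+}\gamma_{j-}+\gamma_{j+}\gamma_{i-}.
\]
We take $\chi(e_{12})=1$ and $\chi(e_{11})=\chi(e_{22})=0$.

We use two gradings. The {\em charge} of $\gamma_{i\pm}$ is $\pm1$. The {\em weight} of $\gamma_{1\epsilon}$ is $1$ and that of $\gamma_{2\epsilon}$ is $-1$. Each $\beta$ has the charge and weight opposite to those of its conjugate $\gamma$. The currents have charge $0$, so the subspace $\A_2$ of charge $2$ is a module in the Kazhdan--Lusztig category. The weight is defined by a torus of $Sp_4$ that fixes $f$ and $x$. The element of $Sp_4$ that exchanges the indices $1$ and $2$ also fixes $f$ and $x$, and it reverses the weight.

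The equations $e_{ij}=\chi(e_{ij})$ cut out transversally the disjoint union $\Sigma\subset\C^4$ of the two curves
\[
\{\gamma_{1+}\gamma_{2-}=1,\ \gamma_{1-}=\gamma_{2+}=0\},\qquad
\{\gamma_{2+}\gamma_{1-}=1,\ \gamma_{1+}=\gamma_{2-}=0\}.
\]
Filter $C(\fn,\A)$ increasingly by the total number of factors $\beta$ and $c$. The associated graded complex is the classical BRST complex. By transversality, its cohomology is the ring of functions on the arc space of $T^*\Sigma$, in degree $0$. The first curve has the coordinate $\gamma_{1+}$, whose weight equals its charge. The second has the coordinate $\gamma_{2+}$, whose weight is opposite to its charge. Hence $H_f(\A_2)$ is nonzero, and its only weights are $2$ and $-2$.

Next we find an irreducible subquotient $L$ of $\A_2$ with $H_f(L)\neq0$. Choose $v\neq0$ in a generalized eigenspace of $L_0$ on $H_f(\A_2)$. Choose a submodule $X\subset\A_2$ that is maximal subject to $v\notin H_f(X)$. By (a), the reduction of every nonzero submodule of $\A_2/X$ contains the image of $v$. Since $k+3>0$, the number $h_\mu-\mu(x)$ tends to infinity with $\mu$. By (c), the singular vectors of $\A_2/X$ therefore have only finitely many highest weights $\mu$. Take a singular vector with $h_\mu$ maximal. The submodule $L$ that it generates has no singular vector below its top, so $L$ is irreducible. Also $H_f(L)\neq0$.

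The weights of $H_f(L)$ lie in $\{2,-2\}$. Both occur, since an element of $Sp_4$ exchanges them. The weights of $\g^f$ are $0$ and $\pm2$. By (b), the $W$-algebra is generated by fields of these weights, and none of them can connect the weights $2$ and $-2$. So the two weight spaces of $H_f(L)$ are submodules.
\end{proof}

\begin{remark}
The level $-1$ is not admissible for $\mathfrak{sp}_4$, so the example is consistent with the conjecture of \cite{KRW} for admissible modules. It shows that Corollary \ref{KLcor}(1), which holds at all levels, does not extend to all types.
\end{remark}

\end{document}
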